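# Single-Exponential Bounds on the Excluded Minors for Treewidth using Linear Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the size of the excluded minors for the graphs of treewidth at most $k$. The best upper bound we know of, due to Lagergren (1998), is $2^{2^{O(k^5)}}$. We show that every excluded minor has at most $2^{O(k\log k)}$ edges. The proof builds a search tree whose measure is the gap between $k$ and the value of a cut linear program. The dual solutions collected along the tree certify that the treewidth exceeds $k$, and only a few edges can be indispensable to this certificate. We also show that some excluded minors have $2^{\Omega(\sqrt k)}$ edges, so the maximum size is $2^{k^{\Theta(1)}}$. As applications, we obtain sparsifiers that preserve treewidth exactly, and a doubly exponential bound on the number of excluded minors.

## 1 Introduction and Motivation

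A graph is an *excluded minor for treewidth $k$* if its treewidth exceeds $k$ while each of its proper minors has treewidth at most $k$. For $k=1$ and $k=2$ the only such graphs are $K_3$ and $K_4$, respectively, and for $k=3$ there are four [2, 16]. Robertson and Seymour [15] proved that the list is finite for every $k$, but their proof gives no bound on the graphs in it. This leads to the following problem.

> **Size of Treewidth Obstructions**
>
> *Given:* A positive integer $k$.
>
> *Quantity:* The maximum number $\mathrm{obs}(k)$ of edges of an excluded minor for treewidth $k$.
>
> *Problem:* Does $\mathrm{obs}(k)$ grow polynomially, exponentially or doubly exponentially?

Lagergren and Arnborg [11] gave the first explicit bound. Lagergren [10] then proved $\mathrm{obs}(k)\le 2^{2^{O(k^5)}}$, and to the best of our knowledge this has not been improved. His argument shortens long paths in a tree decomposition. It bounds the depth of the decomposition by an exponential, and passing from depth to size costs a second exponential. Several related width parameters are known to need only one (Table 1).

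| Parameter | Previous upper bound | This paper |
|---|---|---|
| Pathwidth | $2^{O(k^4)}$ [10] | |
| Matroid branch-width | $2^{O(k)}$ [8] | |
| Rank-width (vertex-minors) | $2^{O(k)}$ [14] | |
| Treewidth | $2^{2^{O(k^5)}}$ [10] | between $2^{\Omega(\sqrt k)}$ and $2^{O(k\log k)}$ |

*Table 1: The size of the largest obstruction for width $k$.*

**Our Results and Methodology.** We prove the following two theorems.

**Theorem 1.** *Every excluded minor for treewidth $k$ has at most $2^{O(k\log k)}$ edges.*

**Theorem 2.** *For every $k\ge16$, some excluded minor for treewidth $k$ has at least $2^{\lfloor\sqrt k\rfloor-3}$ edges.*

We know of no earlier superpolynomial lower bound.

The proof of Theorem 1 uses an idea from parameterized algorithms. Lokshtanov, Narayanaswamy, Raman, Ramanujan and Saurabh [12], building on Cygan et al. [7], measure a Vertex Cover instance by the budget minus the optimum of a linear program (LP). They preprocess until the LP optimum is unique, after which every branch lowers the measure by at least $\frac12$.

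We apply this scheme to the LP for a minimum vertex cut between two separations, with a bramble guiding the preprocessing. This gives a search tree of depth $O(k)$ and polynomial degree (Section 3). We use the tree as a certificate: deleting or contracting an edge away from its few marked vertices cannot lower the treewidth to $k$ without changing one of its LP values (Section 4). Theorem 1 follows by counting the edges that can be neither deleted nor contracted (Section 5). Theorem 2 is proved in Section 6.

The closest earlier technique is the $2^{O(k^2)}n^4$ time treewidth algorithm of Korhonen and Lokshtanov [9]. Our frames are a form of their torso tree decompositions. We also adapt their pulling lemma, safe separations, leaf pushing, and hitting set for important separators. Their search grows separations around all of $k+2$ terminals, with a flow measure of order $k^2$. Ours follows a single path of the decomposition, chosen so that its side branches are small. Lemma 7 adapts Bellenbaum and Diestel's proof [3] of Thomas's theorem on lean decompositions [18].

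## 2 Preliminaries

Graphs are finite and simple, and $V$ denotes the vertex set of the graph at hand. A *separation* is a pair $X=(A_X,B_X)$ with $A_X\cup B_X=V$ and no edge between $A_X\setminus B_X$ and $B_X\setminus A_X$. Its *separator* is $\partial X=A_X\cap B_X$, its *order* is $|X|=|\partial X|$, and its *reverse* is $X^*=(B_X,A_X)$. We put $X+v=(A_X\cup\{v\},B_X)$.

We write $X\le Y$ if $A_X\subseteq A_Y$ and $B_X\supseteq B_Y$. The join and the meet are
$$X\vee Y=(A_X\cup A_Y,\,B_X\cap B_Y),\qquad X\wedge Y=(A_X\cap A_Y,\,B_X\cup B_Y).$$
Their separators lie in $\partial X\cup\partial Y$. Since $|X|=|A_X|+|B_X|-|V|$, we have
$$|X\vee Y|+|X\wedge Y|=|X|+|Y|.\tag{1}$$

Let $\kappa(S,T)$ be the optimum of the LP that minimizes the total of nonnegative vertex weights, subject to every $S$–$T$ path having weight at least $1$. By Menger's theorem, the LP and its dual have integral optima. Thus $\kappa(S,T)$ is the maximum number of disjoint $S$–$T$ paths. It is also the minimum order of an *$(S,T)$-separation*, that is, one with $S\subseteq A_X$ and $T\subseteq B_X$. We say that $S$ is *linked to $T$ in $C$* if there are $|S|$ disjoint $S$–$T$ paths within $C$.

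For $P\le Q$, let $[P,Q]=\{X:P\le X\le Q\}$. A member of least order is called *minimum*.

**Lemma 1.** *Let $P\le Q$.*

1. *For every $(\partial P,\partial Q)$-separation $X$, some member of $[P,Q]$ has its separator inside $\partial X$. Hence the minimum members have order $\kappa(\partial P,\partial Q)$.*
2. *There is a largest minimum member.*
3. *If $X$ is minimum, then $\partial X$ is linked to $\partial P$ in $A_X$ and to $\partial Q$ in $B_X$.*

*Proof.* For the first part take $(X\vee P)\wedge Q$. By (1), minimum members are closed under joins, which gives the second part. For the third, take $|X|$ disjoint $\partial P$–$\partial Q$ paths. Each meets $\partial X$ exactly once, and we cut it there. ∎

A *bramble* is a family of connected vertex sets, any two of which intersect or are joined by an edge. Its *order* is the least size of a set meeting all its members. Seymour and Thomas [17] proved that the maximum order of a bramble in $G$ is $\mathrm{tw}(G)+1$.

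## 3 A Search Tree for an Excluded Minor

Fix an excluded minor $G$ for treewidth $k\ge1$. Deleting a vertex lowers treewidth by at most one, so $\mathrm{tw}(G)=k+1$. Fix a bramble of order $k+2$, and a set $W$ of $k+2$ vertices meeting all its members.

Let $X$ have order at most $k+1$. Some bramble member avoids $\partial X$, and all such members lie on the same side. We call $X$ *forward* if they lie in $B_X\setminus A_X$, and *backward* otherwise. We use these words only for separations of order at most $k+1$.

We build one tree for each ordered partition $W_0,\dots,W_m$ of $W$ with $|W_0|=|W_m|=1$. Write $W_{<i}$ and $W_{\ge i}$ for the corresponding unions. A *position* is a pair $(i,X)$ with $1\le i\le m$, $W_{<i}\subseteq A_X$ and $W_{\ge i}\subseteq B_X$. Positions are ordered coordinatewise.

A *state* consists of two positions $(a,L)\le(b,R)$, its *ends*, with $L$ forward and $R$ backward. The root state has ends $(1,(W_0,V))$ and $(m,(V,W_m))$. The positions between the ends of a state are the pairs $(i,X)$ with $a\le i\le b$ and
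$$X\in[\,L\vee(W_{<i},V),\ R\wedge(V,W_{\ge i})\,].\tag{2}$$
Let $\lambda$ be their least order, and call those of order $\lambda$ *optimal*. Thus $\lambda$ is the least of $b-a+1$ LP values, and $\lambda\le k+1$.

To *record* an interval $[P,Q]$ is to add the pair $(\partial P,\partial Q)$ to a global list $\mathcal L$. At each state we record the intervals (2), then preprocess, and then branch.

### 3.1 Preprocessing

**Preprocessing Rule.** *If some optimal position is forward, replace $(a,L)$ by a maximal such position. Then, if some optimal position of the resulting state is backward, replace $(b,R)$ by a minimal such position.*

**Lemma 2.** *The rule preserves $\lambda$, and afterwards every optimal position is an end.*

*Proof.* Each replacement shrinks the set of positions and keeps an optimal one. A remaining forward optimal position equals the left end by maximality. A remaining backward one equals the right end by minimality. ∎

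### 3.2 Branching

We use a version of the standard branching on important separators [5, 13].

> **Push$(P,Q)$.** Record $[P,Q]$, and let $X$ be its largest minimum member.
>
> 1. If $|X|>k+1$, stop.
> 2. If $\partial X\subseteq B_Q$, output $X$ and stop.
> 3. Choose $v\in\partial X\setminus B_Q$ and a neighbor $u\notin A_X$ of $v$. Make the *keep call* Push$(X,\,Q\wedge(V,\{v\}))$ and the *advance call* Push$(X+u,\,Q)$.

The neighbor $u$ exists, since otherwise removing $v$ from $B_X$ would lower the order. Also $u\in A_Q$, so $X+u\le Q$.

Consider the calls reached through advance calls alone, including the initial call. A *candidate* is a vertex of $\partial X$ at one of these calls with $|X|\le k+1$.

**Lemma 3.** *Push$(P,Q)$ makes $O(4^k)$ calls and has $O(k^2)$ candidates. Let $X_0$ be an output and let $K$ be a set with $K\cap\partial X_0\subseteq B_Q$. Then $\partial X_0\subseteq K$, or $\partial X_0\setminus K$ contains a candidate.*

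*Proof.* Neither of the numbers $|A_P\cap B_Q|\le\kappa(\partial P,\partial Q)$ ever decreases. A keep call increases the first. An advance call increases the second, because $X$ is the largest minimum member. This gives both bounds.

If no keep call leads to $X_0$, then $\partial X_0$ consists of candidates. Otherwise, let $v$ be the vertex of the first keep call leading to $X_0$. It is a candidate, it belongs to $\partial X_0$, and it lies outside the original $B_Q$. Hence $v\notin K$. ∎

Suppose that the left end of the preprocessed state is optimal, and put $K=\partial L$.

> **Branching Rule.** Run Push on the following intervals.
>
> **B1.** For each $x\in K$: $\ P=L$ and $Q=R\wedge(V,\,W_{\ge a}\cup(K\setminus\{x\}))$.
>
> **B2.** If $a<b$: $\ P=(W_a,V)$ and $Q=L^*\wedge R\wedge(V,\,W\setminus W_a)$.
>
> If $|K|\le k$, create a child with ends $(a,L+v)$ and $(b,R)$ for every candidate $v\in A_R\setminus A_L$.

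The separation $L+v$ is forward, since adding $v$ does not change $A_L\setminus B_L$. If the left end is not optimal, then the right end is. We then apply the mirror image of the rule, obtained by reversing the partition and all separations.

### 3.3 Analysis

Let $Z$ be the union of $W$, all recorded sets, and the separators of all outputs and all ends of states, before and after preprocessing.

**Lemma 4.** *We have $|\mathcal L|,|Z|\le2^{O(k\log k)}$, and every recorded set has $O(k)$ vertices.*

*Proof.* For a preprocessed state with $c\in\{1,2\}$ optimal positions, define the measure
$$\mu=k+1-\lambda+c/2,$$
so that $0<\mu\le k+2$. Branching removes an optimal end from the set of positions. If $c=2$, the child has the same $\lambda$ and has $c=1$. If $c=1$, the child has a larger $\lambda$. In both cases $\mu$ drops by at least $\frac12$.

Thus each of the at most $(k+2)^{k+2}$ trees has depth $O(k)$ and degree $O(k^3)$. Each state records $2^{O(k)}$ pairs. A recorded set consists of vertices of $\partial L\cup\partial R\cup W$ and at most $k+2$ others. ∎

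## 4 The Search Tree is a Certificate

Let $G'$ be either $G-e$, where $e$ has an end outside $Z$, or $G/e$, where $e$ has both ends outside $Z$. Call $G'$ *faithful* if $\kappa_{G'}(S,T)=\kappa_G(S,T)$ for all $(S,T)\in\mathcal L$.

**Theorem 3.** *If $G'$ is faithful, then $\mathrm{tw}(G')>k$.*

Throughout this section, assume for a contradiction that $G'$ is faithful and has treewidth at most $k$. We will find an infinite branch in one of the finite trees of Section 3.

A separation of $G-e$ is *good* if it is also a separation of $G$. A separation of $G/e$ is *good* if its separator avoids the contracted vertex. We identify it with the separation of $G$ obtained by undoing the contraction. Good separations are closed under joins, meets and reversal, and the identification respects these operations and the order. Every separation of $G$ with its separator in $Z$ is good.

**Lemma 5.** *Suppose that Push$(P,Q)$ is called during the search. Let $Y\in[P,Q]$ be a separation of $G'$, good or not, with $|Y|\le k+1$. Then some output $X_0$ satisfies $|Y\vee X_0|\le|Y|$ and $\partial X_0\subseteq\partial(Y\vee X_0)$.*

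*Proof.* By faithfulness, the separation $X$ of this call is also minimum in $G'$. Hence $|X|\le k+1$, and by (1) the separation $Y'=Y\vee X$ has order at most $|Y|$. If $X$ is output, then $\partial X\subseteq A_X\cap B_Q\subseteq\partial Y'$.

Otherwise consider $v$ and $u$. They lie in $Z$, so they are adjacent in $G'$. If $v\in B_{Y'}$, then $Y'$ lies in the interval of the keep call. If not, then $u\in A_{Y'}$, and $Y'$ lies in the interval of the advance call. Apply induction to that call. Its outputs satisfy $X_0\ge X$, so $Y'\vee X_0=Y\vee X_0$. ∎

### 4.1 Frames

In a tree decomposition $(T,\beta)$, the *adhesion* $\partial f$ of a tree edge $f$ is the intersection of its two bags, and $|\partial f|$ is the *order* of $f$. The *core* of a node is the union of the adhesions of its edges. A directed tree edge $f$ *carries* the separation $\sigma(f)$ whose sides are the unions of the bags behind it and beyond it. These separations increase along directed paths.

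**Definition 1.** A *frame* is a tree decomposition of $G'$ with the following properties.

- The tree has maximum degree three.
- The leaves correspond bijectively to $W$. The leaf $w$ has bag $\{w\}$, and $w$ also lies in the neighboring bag.
- Every core has at most $k+1$ vertices. The bags may be arbitrarily large.

Frames exist. Take a decomposition of width at most $k$, attach the leaves for $W$, and split the nodes of large degree. Then repeatedly merge any other leaf into its neighbor.

A node of degree three is a *fork*, and every frame has exactly $k$ forks. A *tube* is a maximal path whose internal nodes have degree two.

A tree edge is *good* if it carries a good separation, and *bad* otherwise. The bad edges form a subtree. In $G/e$ they are the edges whose adhesions contain the contracted vertex. In $G-e$ they form the path between the two subtrees whose bags contain the ends of $e$.

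**Lemma 6.** *Let $T'$ be a nonempty subtree of a frame. Suppose that every edge leaving $T'$, directed outwards, carries a good backward separation. Then $T'$ contains a bad edge. In particular, every frame has a bad edge.*

*Proof.* Suppose not. Direct each edge with an end in $T'$ so that it carries a forward separation. Then some node $y$ of $T'$ is a sink. Its core is a set of at most $k+1$ vertices of $G$, so some bramble member avoids it. This member contains a vertex $w\in W$. The edge from $y$ towards the leaf $w$ is therefore forward, a contradiction. ∎

**Halves.** The following construction is a form of the pulling lemma of [9]. Let $X=(A,B)$ be a separation of $G'$, and let $\emptyset\ne U\subseteq W\cap A$. Let $z$ be a node such that the leaves in $U$ lie in one component of $T-z$. Suppose that $\partial X$ is linked to the core of $z$ in $B$.

Root $T$ at $z$, and let $C_y$ be the union of the bags at or below $y$. Give each node $y$ the bag
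$$(\beta(y)\cap A)\cup(\partial X\cap C_y).$$
Merge every subtree that has no leaf in $U$ into its parent. The result is a tree decomposition of $G'[A]$ whose root bag contains $\partial X$. We call it the *half for $(X,U)$ rooted at $z$*, and we count $\partial X$ as an adhesion of its root.

Let $S$ be the core of $y$, or the adhesion of the edge above $y$. Its counterpart in the half lies in $(S\cap A)\cup(\partial X\cap C_y)$, and so has size at most
$$|S|-|S\setminus A|+|(\partial X\cap C_y)\setminus S|.\tag{3}$$
The linking path from a vertex of $(\partial X\cap C_y)\setminus S$ must meet $S$, and it does so outside $A$. Hence (3) is at most $|S|$.

Joining the roots of halves for $(X,U)$ and $(X^*,W\setminus U)$ therefore gives a frame. The joining edge carries $X$. In the first half, the copy of an edge $f$ directed towards the root carries $\sigma(f)\wedge X$. This equals $\sigma(f)$ whenever $\sigma(f)\le X$. The second half behaves in the same way with $X^*$.

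**Insertion.** Consider a directed path with first edge $f$ and last edge $h$, possibly $f=h$, that contains an edge of a tube $t$. Let $U$ be the set of leaves behind $t$. Let $X$ be a $(U,W\setminus U)$-separation such that $\partial X$ is linked to $\partial f$ in $A_X$ and to $\partial h$ in $B_X$.

To *insert $X$ into $t$ along this path* is to join the half for $(X,U)$ rooted at the head of $h$ with the half for $(X^*,W\setminus U)$ rooted at the tail of $f$.

The new frame has the same arrangement of leaves, forks and tubes. Each fork retains copies of its three edges. The new tube $t$ consists of the joining edge and copies of edges of $t$ and of the path. Every other tube consists of copies of its own edges.

### 4.2 Main structural lemmas

A *spine* of a frame $F$ is a path $\Pi$ between two leaves that contains an end of some bad edge. Each fork on $\Pi$ has one *side edge*, the edge not on $\Pi$.

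The *cost* of $(F,\Pi)$ is a sum over the forks. A fork on $\Pi$ contributes the order of its side edge. Any other fork contributes the smaller of the orders of its two edges leading away from $\Pi$.

**Definition 2.** A pair $(F,\Pi)$ consisting of a frame and a spine is *extremal* if it minimizes, in this order of priority:

1. the decreasingly sorted list of the core sizes of the forks, lexicographically;
2. the number of *bad incidences*, that is, pairs of a fork and a bad edge at it;
3. the cost.

**Lemma 7.** *Let $(F,\Pi)$ be extremal, and consider any directed path of $F$ with first edge $f$ and last edge $h$. Then the path has edges $g,g'$ on a common tube, possibly equal, with $\kappa(\partial g,\partial g')\le\kappa(\partial f,\partial h)$.*

*Proof.* Pass to a shortest subpath whose first and last edges satisfy the inequality, and rename these edges $f$ and $h$. Put $\ell=\kappa(\partial f,\partial h)$. Every other pair of edges of this path has $\kappa>\ell$. Suppose that the path has a fork in its interior. Then all its adhesions have size greater than $\ell$.

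For a vertex $v$, let $d(v)$ be the least distance from the path to a node whose core contains $v$. If there is no such node, put $d(v)=|V(T)|$. Choose a $(\partial f,\partial h)$-separation $X=(A,B)$ of order $\ell$ minimizing $\sum_{v\in\partial X}d(v)$. By Lemma 1, we may take $X\in[\sigma(f),\sigma(h)]$.

Choose $U\subseteq W\cap A$ with $W\setminus U\subseteq B$, containing all leaves behind $f$ and none beyond $h$. Join the half for $(X,U)$ rooted at the head of $h$ with the half for $(X^*,W\setminus U)$ rooted at the tail of $f$. Every new fork is a copy of an old one.

Let $y$ be an old fork with core $S$. In the rooting of the first half, put $Y=(C_y,(V\setminus C_y)\cup S)$ and $D=(\partial X\cap C_y)\setminus S$. Then $X\vee Y$ is a $(\partial f,\partial h)$-separation with separator $(\partial X\setminus D)\cup(S\setminus A)$. By (3), if $|X\vee Y|>\ell$, then the first copy of $y$ has a smaller core than $y$. The same reasoning applies to the second half.

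**Case 1: $y$ is in the interior of the path.** Let $g$ be the path edge leaving $y$. Then $X\vee Y$ is a $(\partial g,\partial h)$-separation, so its order exceeds $\ell$. By symmetry, both copies have smaller cores.

**Case 2: $y$ is off the path.** Then $C_y$ and $D$ are the same in both rootings. Every vertex of $D$ has a larger value of $d$ than every vertex of $S$. So if $D\neq\emptyset$, the choice of $X$ gives $|X\vee Y|>\ell$, and by symmetry both copies have smaller cores. If $D=\emptyset$, the new cores lie in $S\cap A$ and $S\cap B$. Then either both are smaller than $S$, or one lies in $\partial X$.

**Case 3: $y$ is an end of the path.** Then one copy is a root, which is not a fork.

Thus either both copies of $y$ have smaller cores, or at most one copy is a fork with a core of size greater than $\ell$. No copy has a larger core than $y$.

Let $s$ be the largest core size of a fork of the first kind. Case 1 occurs, so $s>\ell$. The number of forks with core size at least $s'$ does not increase for $s'>s$, and it decreases for $s'=s$. The new frame has a spine by Lemma 6. This contradicts extremality. ∎

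**Lemma 8.** *Let $(F,\Pi)$ be extremal. Let $F'$ be a frame with the same arrangement of leaves, forks and tubes, and let $\Pi'$ correspond to $\Pi$. Suppose that:*

- *at every fork, the core does not grow, good edges stay good, and edges off the spine do not increase in order; and*
- *if all bad edges of $F$ lie on $\Pi$, then all bad edges of $F'$ lie on $\Pi'$.*

*Then $\Pi'$ is a spine and $(F',\Pi')$ is extremal.*

*Proof.* The frame $F'$ has some spine. So, by extremality, it has the same core sizes at forks and the same bad incidences as $F$.

If a fork of $\Pi$ has a bad incidence, then $\Pi'$ is a spine. Otherwise all bad edges of $F$ lie on $\Pi$, since they form a subtree meeting $\Pi$. Then $\Pi'$ is a spine by the second hypothesis and Lemma 6. Finally, the cost does not increase. ∎

We call a modification *safe* if it satisfies these hypotheses. Inserting a good separation is safe whenever the tube and the path both lie on $\Pi$, or neither has an edge on $\Pi$.

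### 4.3 Correctness of the preprocessing and branching rules

Direct $\Pi$, and let $t_1,\dots,t_m$ be its tubes in order. This defines a partition of $W$. The sets $W_0$ and $W_m$ are the ends of $\Pi$, and $W_i$ consists of the leaves reached through the side edge between $t_i$ and $t_{i+1}$.

An extremal pair *realizes* a state $(a,L),(b,R)$ for this partition if $L$ is carried by an edge $f_L$ of $t_a$, and $R$ by a later edge $f_R$ of $t_b$. Both edges are directed along $\Pi$. By Lemma 6 and the connectivity of the bad edges, all bad edges then lie in the middle component of $T-\{f_L,f_R\}$.

**Lemma 9.** *If a state of the search is realized, then so is the preprocessed state.*

*Proof.* By Lemmas 7 and 1, $G'$ has a separation of order at most $\kappa_{G'}(\partial L,\partial R)$ in one of the intervals (2). These intervals were recorded, so faithfulness gives $\kappa_{G'}(\partial L,\partial R)\ge\lambda$.

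Hence, for every optimal position $(i,X)$, the separation $X$ is minimum in $[L,R]$ in $G'$, provided it is good. The new ends are good. By Lemma 1, we can insert the new left end into its tube along the path from $f_L$ to $f_R$. This is safe and retains $R$. We then insert the new right end in the same way, along the path from the current left end to $f_R$. This retains the left end. An end that the rule does not replace needs no insertion. ∎

**Lemma 10.** *If a preprocessed state is realized, then so is one of its children.*

*Proof.* By symmetry, assume that the left end is optimal. Then $K=\partial L$ has size $\lambda$.

It suffices to find a realization in which the core of the head of $f_L$ contains a candidate $v\notin K$. Indeed, we then have $|K|\le k$ and $v\in A_R\setminus A_L$. Subdividing $f_L$ by a node with bag $K\cup\{v\}$ is safe, and the second new edge carries $L+v$.

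**Case 1: some edge of $t_a$ after $f_L$, and not after $f_R$, has an adhesion that does not contain $K$.**

Let $g$ be the first such edge, let $y$ be its tail, and take $x\in K\setminus\partial g$. The core of $y$ contains $K\cup\partial g$. Hence $S=\partial g\cup(K\setminus\{x\})$ has at most $k$ vertices.

Let $C$ be the component of $G'[B_L]-S$ containing $x$, and put $Y=(A_L\cup N[C],\,B_L\setminus C)$. Then
$$\partial Y=(K\setminus\{x\})\cup(N(C)\cap B_L)\subseteq S.$$
Since $C$ avoids $B_{\sigma(g)}$, the separation $Y$ belongs to the interval $[L,Q]$ of B1 for $x$.

Apply Lemma 5 to a minimum member of $[Y,Q]$. We obtain an output $X_0$ and a minimum member $X\ge X_0$ of $[Y,Q]$ with $\partial X_0\subseteq\partial X$. Note that $K\setminus\{x\}\subseteq\partial X$, that $x\notin\partial X$, and that $|X|\le k$.

Take paths linking $\partial X$ to $\partial Y$ in $A_X$. Each nontrivial one ends in $N(C)$. So $C$, together with the path vertices outside $\partial X$, forms a connected set that contains $x$ and avoids $\partial X_0$. As $x\in A_{X_0}$, this set lies in $A_{X_0}\setminus B_{X_0}$. Consequently all the paths lie in $A_{X_0}$. Since $\partial X\subseteq B_{X_0}$, we get $\partial X_0=\partial X$, and this set is linked to the core of $y$ in $A_{X_0}$.

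Build a new frame as follows. Keep everything behind $f_L$. Let $f_L$ lead to a new node with bag $B_L\cap A_{X_0}$. Join this node to the root of the half for $(X_0^*,W_{\ge a})$ rooted at $y$.

The new node has core $\partial X_0\cup\{x\}$, of size at most $k+1$. Since $X_0$ is good, the modification is safe. It retains $L$ and $R$.

If $\partial X_0\subseteq K$, then $(a,X_0)$ is a position of order $\lambda-1$ between the ends, which is impossible. So Lemma 3 gives a candidate in $\partial X_0\setminus K$, as required.

**Case 2: there is no such edge.**

Contract all edges of $t_a$ strictly between $f_L$ and $f_R$. Their adhesions contain $K$, so the result is a frame. If $a=b$, only one node remains between $f_L$ and $f_R$, contrary to Lemma 6. Hence $a<b$, the contraction is safe, and the head $y$ of $f_L$ is now a fork. Let $g$ be its side edge, directed towards $y$, and put $Y=\sigma(g)$.

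**Claim.** $|Y|\le|K|$.

*Proof of the claim.* Replace the part of $\Pi$ before $y$ by a path that leaves $y$ through $g$ and, at each further fork, continues along an edge of larger order. The result is a spine, because all bad edges lie beyond $f_L$.

The forks on the new part contribute the same amount to the cost as before, and so do the forks on neither spine. The forks on the abandoned part contribute no more than before. The contribution of $y$ changes from $|Y|$ to $|K|$. The claim follows from extremality. ∎

Apply Lemma 7 to the path consisting of $g$ and the reverse of $f_L$. These two edges lie on different tubes, so the claim gives $\kappa(\partial Y,K)=|Y|$.

The separation $Y$ belongs to the interval of B2. Lemma 5 gives an output $X_0$ such that $X=Y\vee X_0$ has order at most $|Y|$ and $\partial X_0\subseteq\partial X$. Thus $X$ is minimum in $[Y,L^*]$. Insert it into the tube of $g$ along this two-edge path.

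We check safety, since $X$ need not be good. In the first half, $g$ and the edges behind it keep their separations, and the copy of the reverse of $f_L$ carries $X$. In the second half, each edge carried some $\tau\le Y^*$, and its copy carries $\tau\wedge X^*=\tau\wedge X_0^*$. This is good whenever $\tau$ is. Finally, $X$ is good whenever $Y$ is. So the insertion is safe.

It retains $L$ and $R$, because $X\le L^*\wedge R$. The side edge at $y$ now has adhesion $\partial X$. By Lemma 3, we are done unless $\partial X_0\subseteq K$.

Suppose that $\partial X_0\subseteq K$. Then $(a+1,L\vee X_0)$ is a position of order at most $\lambda$ between the ends. By Lemma 2, it equals $(b,R)$. A bramble member avoiding $K$ therefore lies in $B_L$ and avoids $B_R=B_L\cap B_{X_0}$. Thus $X_0$ is backward.

Insert $X_0$ into the tube of the side edge, along that edge alone. The linking paths are trivial because $\partial X_0\subseteq\partial X$, and the insertion is safe. By Lemma 6, some bad edge lies behind the new edge carrying $X_0$. By connectivity, all bad edges do. Then the path corresponding to $\Pi$ is not a spine, contrary to Lemma 8. ∎

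*Proof of Theorem 3.* An extremal pair realizes the root state for its partition. By Lemmas 9 and 10, the corresponding tree has an infinite branch. This contradicts the depth bound in the proof of Lemma 4. ∎

## 5 Applications

### 5.1 The size of an excluded minor

We need an intertwining bound for two connectivities. Chen and Whittle [6] proved such a bound for matroids, and Chekuri and Chuzhoy [4] proved a related polynomial bound for two linkages. The following version suffices, and we prove it by a pumping argument in the style of [10].

**Lemma 11.** *Let $S_1,T_1,S_2,T_2$ have at most $s$ vertices each. At most $s(2s4^s+1)$ edges $e$ with no end in these sets satisfy both*
$$\kappa_{G-e}(S_1,T_1)<\kappa_G(S_1,T_1)\quad\text{and}\quad\kappa_{G/e}(S_2,T_2)<\kappa_G(S_2,T_2).$$

*Proof.* Fix a maximum family $P_1,\dots,P_\ell$ of disjoint $S_1$–$T_1$ paths, where $\ell\le s$. Every edge in question lies on one of them. Let $e_1,\dots,e_q$ be those on $P_1$, in order, and let $u_i$ be the earlier end of $e_i$.

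The graph $G-e_i$ has an $(S_1,T_1)$-separation of order $\ell-1$, whose separator necessarily avoids $P_1$. Adding $u_i$ to its second side gives an $(S_1,T_1)$-separation of $G$ of order $\ell$. Replace each of these by its join with the earlier ones. By (1), we obtain $(S_1,T_1)$-separations $X_1\le\dots\le X_q$ of order $\ell$ with $u_i\in\partial X_i$. Each $P_j$ meets each $\partial X_i$ exactly once.

Write $A_i=A_{X_i}$. For $\alpha\subseteq\{1,\dots,\ell\}$, let $\alpha_i$ be the set of vertices of $\partial X_i$ on the paths indexed by $\alpha$. For two such index sets $\alpha,\gamma$, define
$$r_i(\alpha,\gamma)=\kappa_{G[A_i]}\big((S_2\cap A_i)\cup\alpha_i,\ (T_2\cap A_i)\cup\gamma_i\big).$$
For $i<q$, define $r_i'$ like $r_{i+1}$, but in the graph $G[A_{i+1}]/e_i$.

Contracting the segments of the paths between $\partial X_i$ and $\partial X_{i+1}$ contracts $e_i$ and leaves a graph containing $G[A_i]$. Hence $r_i\le r_i'\le r_{i+1}\le2s$ pointwise.

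Suppose that $r_i=r_{i+1}$. Take an $(S_2,T_2)$-separation $Y$ of $G/e_i$ of least order. Let $\alpha$ and $\gamma$ index the vertices of $\partial X_{i+1}$ that lie in $A_Y$ and in $B_Y$, respectively. At least $r_i'(\alpha,\gamma)=r_{i+1}(\alpha,\gamma)$ vertices of $\partial Y$ lie in $G[A_{i+1}]/e_i$.

Replace this part of $Y$ by a separation of $G[A_{i+1}]$ attaining $r_{i+1}(\alpha,\gamma)$. The result is an $(S_2,T_2)$-separation of $G$ of order at most $|Y|$, contrary to the choice of $e_i$.

So $\sum_{\alpha,\gamma}r_i(\alpha,\gamma)$ strictly increases with $i$, and $q\le2s4^s+1$. The same bound holds for every $P_j$. ∎

*Proof of Theorem 1.* Every proper minor of $G$ has treewidth at most $k$. By Theorem 3, none of the graphs $G'$ is faithful. So deleting any edge with an end outside $Z$ lowers $\kappa$ for some pair in $\mathcal L$. The same is true for contracting any edge with both ends outside $Z$. We count three kinds of edges.

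- At most $|Z|^2$ edges have both ends in $Z$.
- Fix a maximum family of disjoint paths for each pair in $\mathcal L$. An edge with exactly one end in $Z$ lies on one of these paths, so there are at most $2|Z||\mathcal L|$ such edges.
- By Lemma 11 with $s=O(k)$, at most $|\mathcal L|^2\,2^{O(k)}$ edges have no end in $Z$.

By Lemma 4, the total is $2^{O(k\log k)}$. ∎

### 5.2 Exact treewidth sparsifiers

Chekuri and Chuzhoy [4] showed that a graph of treewidth $k$ has a topological minor of size polynomial in $k$ that retains the treewidth up to a polylogarithmic factor. We obtain a version with no loss.

**Corollary 1.** *Every graph of treewidth $k\ge2$ has a subgraph of treewidth $k$ with at most $2^{O(k\log k)}$ vertices of degree greater than two.*

*Proof.* The graph contains, as a minor, an excluded minor $H$ for treewidth $k-1$. Take a minimal subgraph with $H$ as a minor. Its branch sets are trees, and the tree for $v$ contains at most $\deg_H(v)$ vertices of degree greater than two. Now apply Theorem 1. ∎

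By Theorem 2, this bound cannot be made polynomial.

### 5.3 Listing the excluded minors

**Corollary 2.** *There are at most $2^{2^{O(k\log k)}}$ excluded minors for treewidth $k$, and they can be listed in time $2^{2^{O(k\log k)}}$.*

*Proof.* Excluded minors have no isolated vertices. Enumerate all such graphs within the bound of Theorem 1. Test each of them, together with its one-edge deletions and contractions, using the $n^{k+O(1)}$ time algorithm of [1]. ∎

## 6 Large Excluded Minors

We build a graph of treewidth greater than $k$ with many edges that can be neither deleted nor contracted without losing this property.

**Construction.** Let $r=\lfloor\sqrt k\rfloor-1\ge3$. Let $O$ be the disjoint union of a set of size $2r$ and sets $Y_p^0,Y_p^1$ of size $p-2$, for $3\le p\le r$. Then $|O|=r^2-r+2$, and so $3r+|O|\le k+1$. Put $M=r+|O|$.

Take a complete binary tree with its root $\rho$ at level $r$ and its leaves at level $2$. Each node $x$ at level $p$ receives a set $I_x$ of $p$ new vertices and a set $O_x\subseteq O$. We put $O_\rho=O$, and for the children $x0,x1$ of $x$ we put $O_{xc}=O_x\setminus Y_p^c$.

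Join $I_x$ completely to $I_{x0}\cup I_{x1}$ if $x$ is internal, and to $O_x$ if $x$ is a leaf. Finally, add a set $D$ of $k+2-M$ vertices, and make $D\cup I_\rho$ and $D\cup O$ cliques. Call the resulting graph $H$.

Let $U_x$ be the union of the sets $I_y$ over the subtree rooted at $x$. Put $V_x=U_x\cup O_x$.

**Lemma 12.** *Let $x$ have level $p$. Let $(I_x,V_x)=X_0\le X_1\le\dots\le X_j$ be separations of $H[V_x]$ with $O_x\subseteq B_{X_j}$ and $|\partial X_j\cap U_x|<p$. Then $|\partial X_{i-1}\cup\partial X_i|\ge p+|O_x|$ for some $i$.*

*Proof.* We use induction on $p$. Let $h\ge1$ be the first index with $I_x\not\subseteq B_{X_h}$. Then $I_x\subseteq\partial X_{h-1}$. If $x$ is a leaf, then $O_x\subseteq\partial X_h$, and we are done.

Otherwise $I_{x0}\cup I_{x1}\subseteq A_{X_h}$. For $i\ge h$, call a child $y$ *low at $i$* if $|\partial X_i\cap U_y|<p-1$. Some child is low at $j$. Let $j'\ge h$ be the first index at which a child is low, and say that this child is $x0$.

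Apply induction to the sequence consisting of $(I_{x0},V_{x0})$ followed by the restrictions of $X_h,\dots,X_{j'}$. Two consecutive separators in it together have at least $p-1+|O_{x0}|=|O_x|+1$ vertices.

Suppose that they come from $X_{i-1}$ and $X_i$ with $i>h$. Then $x1$ is not low at $i-1$, and it supplies the remaining $p-1$ vertices.

Otherwise $|\partial X_h\cap V_{x0}|\ge|O_{x0}|$. It suffices to show that $\partial X_h$ has at least $|O_x|$ vertices outside $I_x$. This is clear if $x1$ is not low at $h$. If $x1$ is low at $h$, induction also gives $|\partial X_h\cap V_{x1}|\ge|O_{x1}|$. Since $V_{x0}\cap V_{x1}=O_{x0}\cap O_{x1}$, we again obtain at least $|O_{x0}\cup O_{x1}|=|O_x|$ vertices. ∎

**Lemma 13.** *We have $\mathrm{tw}(H)>k$. If $x$ is a leaf and $e$ joins $I_x$ to $O_x$, then both $H-e$ and $H/e$ have treewidth at most $k$.*

*Proof.* In any tree decomposition, take a path from a bag containing $D\cup I_\rho$ to a bag containing $D\cup O$. Restrict the separations on this path to $V_\rho$. Put $(I_\rho,V_\rho)$ before them and $(V_\rho,O)$ after them. Any two consecutive separators lie in a common bag, which also contains $D$. By Lemma 12, some bag has at least $M+|D|=k+2$ vertices.

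For the second statement, let $\rho=x_r,\dots,x_2=x$ be the path to $x$. Let $J_p$ be the union of the sets $I_y$ over the siblings $y$ of $x_{r-1},\dots,x_p$, with $J_r=\emptyset$. By downward induction, $|J_p|+p+|O_{x_p}|=M$ for every $p$. Form a path of bags, each consisting of $D$ and one of the following sets, in this order:

- $J_{p-1}\cup I_{x_p}\cup I_{x_{p-1}}$, for $p=r,\dots,3$;
- the *middle* set $J_2\cup I_x\cup O_x$;
- $J_{p-1}\cup O_{x_p}$, for $p=3,\dots,r$.

The sets of the first kind have size less than $M$, since $|O_{x_p}|\ge2r$. The middle set has size $M$, and the sets of the last kind have size $M-1$.

For $3\le p\le r$, let $y$ be the sibling of $x_{p-1}$. Attach the subtree rooted at $y$ to the bag $D\cup J_{p-1}\cup O_{x_p}$. Give each node $z$ of this subtree the bag $O_y\cup I_z\cup I_{z0}\cup I_{z1}$, omitting the last two sets when $z$ is a leaf. These bags have size at most $3r+|O|\le k+1$.

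This is a tree decomposition of $H$ in which the middle bag has size $k+2$ and all other bags are smaller. Write $e=uv$ with $u\in I_x$. Contracting $e$ shrinks the middle bag. For the deletion, note that $v$ is absent from the preceding bag and $u$ is absent from the following one. So in $H-e$ we may replace the middle bag by a copy without $v$, followed by a copy without $u$. ∎

*Proof of Theorem 2.* The graph $H$ has a minor $H'$ that is an excluded minor for treewidth $k$. Fix a model of $H'$ in $H$, and choose one edge $e$ as in Lemma 13 for each of the $2^{r-2}$ leaves. If $e$ did not represent an edge of $H'$, then $H'$ would be a minor of $H-e$ or of $H/e$, which is impossible. Hence $H'$ has at least $2^{r-2}=2^{\lfloor\sqrt k\rfloor-3}$ edges. ∎

## 7 Conclusion

We have shown that branching with an LP measure can bound the size of obstructions, because the dual solutions along a small search tree form a small certificate. For treewidth this gives
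$$2^{\Omega(\sqrt k)}\le\mathrm{obs}(k)\le2^{O(k\log k)},$$
which rules out both polynomial and doubly exponential growth. The exact order of the exponent remains open. Our search is guided by a bramble and does not by itself compute treewidth. It would be interesting to know whether the sparsifier of Corollary 1 can be found in time $2^{O(k\log k)}n$.
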